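\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage[centering,vscale=0.75,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbL}{\mathbb L}
\newcommand{\bbP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
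\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fW}{\mathfrak W}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sz}{\mathsf z}
\newcommand{\out}{\mathrm{out}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Csp}{C^{\mathrm{sp}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Wall}{Wall}

\begin{document}
\title[Wall-crossing for holomorphic cylinders]{The wall-crossing formula for holomorphic cylinders in log Calabi-Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14N35; Secondary 14J33, 14G22, 14A21}
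\keywords{cylinder, wall-crossing, broken line, non-archimedean geometry, punctured map, log Calabi-Yau}

\begin{abstract}
We count non-archimedean holomorphic cylinders, and more generally rational curves with several boundary circles, in a log Calabi-Yau pair of any dimension with maximal boundary.
The interior need not be affine, and the spine need not extend to infinity.
We prove that the count is an explicit product of coefficients of powers of the Gross-Siebert wall functions.
This contains Yu's symmetry property and his focus-focus computation.
When the interior is affine and the boundary is the support of a nef divisor, it follows that the non-archimedean and logarithmic scattering diagrams coincide, as conjectured by Keel, White and Yu, and that the wall functions have nonnegative integer coefficients.
The main tool is a formal moduli stack of maps with nilpotent poles.
\end{abstract}

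\maketitle
\tableofcontents

\section{Introduction}

The mirror of a Calabi-Yau manifold is glued from torus charts by wall-crossing transformations.
In the SYZ picture, the coefficients of these transformations should count holomorphic cylinders whose boundary circles lie on torus fibers on either side of a wall.
Yu \cite{Y1} defined such numbers for log Calabi-Yau surfaces by non-archimedean methods.
He proved that they are independent of the orientation of the cylinder, and he checked the expected wall-crossing formula for one focus-focus singularity.
Hinault and Yu \cite{HY} have since established the formula for all affine log Calabi-Yau surfaces.
In this paper we prove it in every dimension, without any affineness assumption, and for two or more boundary circles.

\bigskip
We now describe the result.
Let $(Y,D)$ be a log Calabi-Yau pair with maximal boundary, or a maximal degeneration of Calabi-Yau manifolds, as in Definition \ref{def:pair}.
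Its tropical base $B$ carries the canonical wall structure of Gross and Siebert \cite{GS}.
This attaches to a general point $x$ of a wall the function
\[f_x=\exp\Big(\sum_\tau k_\tau W_\tau\,\sQ^{\beta_\tau}\sz^{-u_\tau}\Big),\]
where the $W_\tau$ are punctured Gromov-Witten invariants.
Let $L$ be a spine, that is, a piecewise affine tree in $B$, transverse to the walls.
At each crossing point $x$ it has a crossing multiplicity $l_x$ and a bend $w_x$.

We consider analytic curves with spine $L$ and class $\beta$ which pass through a given point and satisfy the toric tail condition of \cite{KY,KWY} at the boundary.
We construct a proper moduli stack for them, with a virtual class of dimension zero.
Its degree is the number $N(L,\beta)$.
Our main result, Theorem \ref{thm:main}, is the formula
\begin{equation}\label{eq:intro}
\sum_\beta N(L,\beta)\,\sQ^\beta=\sQ^{\delta_L}\prod_x\,[\sz^{-w_x}]\,f_x^{\,l_x}.
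\end{equation}
Here the brackets extract a coefficient, and $\delta_L$ is an explicit sum of one-dimensional strata of $D$.

For extendable spines on surfaces, $N(L,\beta)$ is the number defined in \cite{Y1}.
The right side of \eqref{eq:intro} does not see where the point constraint is placed, so the symmetry property of \cite{Y1} holds in complete generality.
So do the gluing formula of \cite{Y2} and the relation with broken lines conjectured there.

Suppose that $Y\setminus D$ is affine and that $D$ is the support of an effective nef divisor.
The second condition can be arranged for every affine log Calabi-Yau variety with maximal boundary (Lemma \ref{lem:mmp}).
Then $N(L,\beta)$ is the length of a finite scheme.
Hence the $f_x$ have nonnegative integer coefficients.
Moreover, the scattering diagram and the mirror algebra of Keel, White and Yu agree with those of Gross and Siebert, as predicted in \cite[\S1 and \S18]{KWY}.

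We leave two comparisons open.
When $Y\setminus D$ contains complete rational curves, we use algebraic virtual classes as in \cite{Y1}, and we do not compare them with the analytic ones of \cite{PY}.
Without the nef divisor, our moduli stack may contain curves with sphere bubbles meeting $D$.
They are included in \eqref{eq:intro}, and we do not determine their contribution separately.

\bigskip
The paper is organized as follows.
Section \ref{sec:pairs} fixes the setting.
Section \ref{sec:trop} introduces twigs, walls and spines.
In Section \ref{sec:formal} we construct a formal model of the moduli space.
The point is that modulo any power of the uniformizer, a toric tail is a modification of a torus torsor at one point of the domain.
In Section \ref{sec:special} we prove that the special fiber is proper and compute its virtual degree.
In Section \ref{sec:formula} we algebraize the formal model and obtain \eqref{eq:intro}.
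Section \ref{sec:consequences} contains the consequences, and Section \ref{sec:example} an example.

\bigskip
\paragraph{\bfseries Related works}
Keel and Yu \cite{KY} extended the counts and their symmetry to affine log Calabi-Yau varieties containing a torus.
Keel, White and Yu \cite{KWY} defined counts without the torus, assuming that the variety has a proper exhaustion.
In the presence of a torus and of a nef boundary divisor, Johnston \cite{J} proved that the two mirror algebras agree.
Under the same nefness assumption, Hinault and Yu \cite{HY} compared counts of \emph{closed} cylinders in affine varieties of any dimension with logarithmic invariants.
They deduced the equality of scattering diagrams for surfaces.
They list curves with boundary, more than two legs, and virtual counts as open directions.

We take from \cite{J,HY} the strategy of specializing the point constraint to a zero-dimensional stratum, and from \cite{ACGS1,AW} the decomposition of the special fiber by way of the Artin fan.
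Lemma \ref{lem:dim} is due to Gross and Siebert \cite[\S2]{GS}.
Our splitting uses the evaluation stacks of \cite{ACGS2}.
The analogous step in \cite{GS,HY} relies on Wu's formula \cite{Wu}; here it is a direct computation.
Maps with nilpotent poles appear, in another context, in the formal loop spaces of \cite{KV}.

\section{Log Calabi-Yau pairs}\label{sec:pairs}

\begin{defin}[cf.\ {\cite[Assumptions 1.1, 1.2]{GS}}]\label{def:pair}
A \emph{log Calabi-Yau pair} consists of a connected smooth complex variety $Y$ of dimension $n\ge2$, a simple normal crossing divisor $D=D_1+\dots+D_r$, and a relation $K_Y+D\equiv\sum\mu_iD_i$ with $\mu_i\in\Q_{\ge0}$.
All intersections of the $D_i$ are assumed connected.
Either $Y$ is projective, or $Y$ is projective with connected fibers over a smooth affine curve, $D$ is the support of one fiber, and the other fibers are smooth.
A stratum is \emph{essential} if it is an intersection of divisors with $\mu_i=0$.
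We require that
\begin{enumerate}[(i)]
\item some essential stratum is a point;
\item the essential strata of dimension one meet only essential divisors;
\item in $Y$, and in each essential stratum of dimension $>1$, the union of the smaller essential strata is connected.
\end{enumerate}
The pair is \emph{semipositive} if some divisor $\sum\kappa_iD_i$ with all $\kappa_i>0$ is nef.
\end{defin}

Looijenga pairs with $r\ge3$ are examples; we always assume $r\ge 3$ for them, as in \cite{Y1}.
Degenerations are always semipositive.
By \cite[Proposition 1.3]{GS}, every essential stratum contains an essential point.
Moreover, an essential stratum of dimension one is a projective line containing exactly two zero-dimensional strata.

Put $X=Y\setminus D$.
Let $\NE(Y)$ be the monoid of numerical classes of effective proper $1$-cycles.
We measure their degree with a fixed very ample divisor, and write $D\cdot\beta=(D_i\cdot\beta)_i\in\Z^r$.

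Let $\Sigma\subset\R_{\ge0}^r$ be the union of the coordinate cones $\sigma$ for which $Y_\sigma=\bigcap_{i\in\sigma}D_i$ is nonempty; we identify a cone with its set of indices.
The \emph{tropical base} $B\subset\Sigma$ is the union of the essential cones.
For an essential cone $\sigma$ of dimension $n$, put $\Lambda_\sigma=\Z^\sigma$.
For one of dimension $n-1$, let $D_{i_+},D_{i_-}$ be the two divisors crossing $Y_\sigma$, and put
\[\Lambda_\sigma=\Z^{\sigma\cup\{i_+,i_-\}}/\Z\,(D\cdot Y_\sigma).\]
The lattices of the two adjacent maximal cones map isomorphically to $\Lambda_\sigma$.
This is the usual $\Z$-affine structure on $B$ away from codimension two.
We write $\Lambda_x=\Lambda_\sigma$ for $x$ in the relative interior of $\sigma$.

A map $S\to\cA\coloneqq[\bbA^r/\Gm^r]$ consists of $r$ line bundles with sections $(\cL_i,s_i)$.
For $m\in\Z^r$ we write $\cL^m=\bigotimes\cL_i^{m_i}$.
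The divisors $D_i$ define a smooth map $Y\to\cA$ with relative tangent bundle $T_Y(-\log D)$.

\begin{lem}\label{lem:torsor}
Let $\sigma$ be an essential cone of dimension $\ge n-1$.
Let $S\to\cA$ be a map such that $s_i=0$ for $i\in\sigma$, and such that at each point the indices of the vanishing sections form a cone of $\Sigma$.
Then a lift to $Y$ amounts to a trivialization of $\cL^m$ for each $m$ in a basis of the dual lattice $\Lambda_\sigma^*\subset\Z^r$.
So the lifts are the sections of a torsor under $\Lambda_\sigma\otimes\Gm$.
\end{lem}
\begin{proof}
A lift is a map $f\colon S\to Y_\sigma$ together with isomorphisms $f^*\cO(D_i)\simeq\cL_i$ respecting the sections.
If $D_i$ misses $Y_\sigma$, the isomorphism is forced.
This settles the case where $Y_\sigma$ is a point.
Otherwise, fix isomorphisms $Y_\sigma\simeq\bbP^1$ and $\cO(D_i)|_{Y_\sigma}\simeq\cO(D_i\cdot Y_\sigma)$, so that the equations of $D_{i_\pm}$ are the homogeneous coordinates.
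A lift then amounts to isomorphisms $\cL_i\simeq\cL_{i_+}^{D_i\cdot Y_\sigma}$ for $i\in\sigma\cup\{i_-\}$, the map being $f=[s_{i_+}:s_{i_-}]$.
\end{proof}

Chow groups have rational coefficients.
We use virtual pullbacks \cite{BF,Ma}.
They commute with projective pushforward and with Gysin maps \cite[Theorems 4.1, 4.3]{Ma}.

\section{Twigs, walls and spines}\label{sec:trop}

\begin{defin}
A \emph{twig} consists of a finite metric tree with a distinguished $1$-valent vertex, called the \emph{tip}, a continuous map from the tree to $\Sigma$, and a class $\beta_v\in\NE(Y)$ for every other vertex $v$.
Let $\sigma(v)$ be the smallest cone containing the image of $v$.
For an edge $e$, let $\beta_e$ be the sum of the $\beta_v$ over the vertices \emph{below} $e$, that is, separated from the tip by $e$.
We require that
\begin{enumerate}[(i)]
\item $\beta_v$ is the class of an effective cycle on $Y_{\sigma(v)}$;
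\item each edge $e$ maps affinely to a cone, with derivative $u_e\coloneqq D\cdot\beta_e$ in the direction of the tip;
\item (stability) a vertex with $\beta_v=0$ has valence at least $3$.
\end{enumerate}
The edge at the tip is the \emph{root edge}, and its other end is the \emph{top vertex}.
\end{defin}

The \emph{type} $\tau$ of a twig consists of the tree, and of $\beta_v$ and $\sigma(v)$ for the vertices other than the tip.
We write $\beta_\tau$ and $u_\tau$ for the class and the derivative of the root edge.
There are finitely many types of bounded degree.
In the space of vertex positions and edge lengths, the closure of the set of twigs of type $\tau$ is a rational cone $\tau_\out$.
Forgetting the root edge gives a cone, again denoted by $\tau$.
The position of the tip is a linear map $h_\tau\colon\tau_\out\to\R^r$.

\begin{lem}[{\cite[\S2]{GS}}]\label{lem:dim}
If the root edge maps to $B$, then $\dim h_\tau(\tau_\out)\le n-1$.
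\end{lem}
\begin{proof}
Call an edge \emph{full} if its images sweep out an $n$-dimensional subset of $B$ as the twig varies in its type.
Since the tree is finite, it suffices to show that a full edge $e$ has a full edge directly below it.

Let $v$ be the lower end of $e$, and $S$ the cone of its positions.
Then $\dim S\ge n-1$.
So $\sigma(v)$ is essential of dimension $\ge n-1$, and all edges at $v$ map to $B$.
As $Y_{\sigma(v)}$ is a point or a line, we have
\begin{equation}\label{eq:balance}
u_e=\sum u_{e'}\quad\text{in }\Lambda_{\sigma(v)},
\end{equation}
where $e'$ runs over the other edges at $v$.
If $\dim S=n$, then $\beta_v=0$, so some $e'$ exists by stability, and it is full.
If $\dim S=n-1$, then $u_e$ is not tangent to $S$.
Hence some $u_{e'}$ is not tangent to $S$, and this $e'$ is full.
\end{proof}

\begin{lem}\label{lem:radial}
For a Looijenga pair, each edge of a twig is either contracted to the origin, or moves radially away from the origin in the direction of the tip.
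\end{lem}
\begin{proof}
We use induction from the leaves.
The claim is clear if the lower end $v$ of the edge $e$ maps to the origin.
Otherwise the edges $e'$ arrive at $v$ radially, with nonzero outward derivatives.
By \eqref{eq:balance}, $u_e$ is radial and equals $\sum u_{e'}$ in $\Z^r$.
So $D\cdot\beta_v=0$, and hence $\beta_v=0$.
By stability the sum is not empty.
\end{proof}

\begin{defin}[{\cite[Definition 3.6]{GS}}]
A \emph{wall type} is a type $\tau$ whose root edge maps to $B$, such that $\dim\tau_\out=\dim h_\tau(\tau_\out)=n-1$.
We let $k_\tau$ be the order of the torsion of the cokernel of $h_\tau$ on lattices.
\end{defin}

Decorated wall types in the sense of \cite{GS} which are not types of twigs have empty moduli spaces, so we ignore them.

\subsection*{The wall functions}

Let $\tau$ be a wall type.
Let $\fV_\tau$ be the stack of the following data:
\begin{itemize}
\item a nodal rational curve with a marked point $o$, and stable classes $\beta_v$ on its components;
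\item a labeling of some of its nodes by the edges of $\tau$ other than the root edge, which exhibits the decorated tree of $\tau$ as a contraction of the dual graph;
\item a map from the curve to $\cA$ with multidegrees $D\cdot\beta_v$, and a lift to $Y$ at $o$.
\end{itemize}
Let $V_\tau$ be the stack of stable maps $f$ to $Y$ with such a labeling.
The map $V_\tau\to\fV_\tau$ has the obstruction theory dual to $R\pi_*(f^*T_Y(-\log D)(-o))$.

Let $\fW_\tau\to\fV_\tau$ be the evaluation stack of punctured maps to $\cA$ marked by $\tau$.
We keep only its open part where the decoration is stable and the multidegrees are as above.
By \cite[Theorems A, B and \S3.5]{ACGS2}, it is reduced and of pure dimension, and
\[M(\tau)\coloneqq\fW_\tau\times_{\fV_\tau}V_\tau\]
is the proper Deligne-Mumford stack of punctured maps to $Y$ marked by $\tau$.
Its virtual class is the virtual pullback of $[\fW_\tau]$.
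This class has dimension zero \cite[\S3]{GS}, and one sets
\[W_\tau=\deg[M(\tau)]^\vir/|\Aut\tau|.\]

We need the toric charts of \cite[\S3.5]{ACGS2}, which are simple in genus zero.
A punctured map to $\cA$ is a piecewise linear function on the dual tree, with values in $r$ copies of the characteristic monoid of the base.
Its slopes are the $u_e$, so it is determined by its value at the vertex carrying $o$.
Take a smooth chart $U$ of the stack of decorated curves, with smoothing parameters $q_e$ for the nodes $e\in E$.
Let $P\subset\Z^r\oplus\Z^E$ be the saturation of the monoid generated by the exponents of the $q_e$ and of the monomials
\[y_i\prod_{e\text{ between }v\text{ and }o}q_e^{-u_{e,i}}\qquad(v\text{ a component},\ 1\le i\le r).\]
Then $\tau$ is a face of the dual cone of $P$.
Over $U$, the stack $\fW_\tau$ is obtained as follows: take the corresponding reduced closed stratum of $U\times_{\bbA^E}\Spec\C[P]$, divide by the torus $\Gm^r$ scaling the $y_i$, and add a lift at $o$.
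The map to $\cA$ is given by
\begin{equation}\label{eq:twigbundles}
\Big(\cO\big(u_{\tau,i}\,o-\textstyle\sum_e u_{e,i}C_e\big),\ y_i\Big).
\end{equation}
Here $C_e$ is the divisor in the universal curve over $U$ formed by the part below $e$ of the fibers over $\{q_e=0\}$.
In particular, $\fW_\tau\to\fV_\tau$ is representable and separated.

Now fix a degree bound $d$.
Choose a finite set of rational cones of dimension $\le n-1$ in $B$ which contains all $(n-1)$-dimensional cones of $B$, and all cones $h_\tau(\tau_\out)$ for types of degree $\le d$ with root edge in $B$.
This is possible by Lemma \ref{lem:dim}.
Let $\Wall$ be their union.
Let $\Sing$ be the union of those faces and pairwise intersections of these cones that have dimension $\le n-2$.
Near a point $x\in\Wall\setminus\Sing$, the set $\Wall$ is a hyperplane, defined by a primitive vector $\nu_x\in\Lambda_x^*$.
The \emph{wall function} of \cite{GS} at $x$ is, modulo classes of degree $>d$,
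\[f_x=\exp\Big(\sum_{\substack{\tau\text{ wall type}\\ x\in h_\tau(\tau_\out)}}k_\tau W_\tau\,\sQ^{\beta_\tau}\sz^{-u_\tau}\Big).\]

\subsection*{Spines}

\begin{defin}
A \emph{spine} $L=(\Gamma,h)$ consists of a finite tree $\Gamma$ with at least one edge and with rational edge lengths, and a continuous map $h\colon\Gamma\to B$.
Vertices map to rational points, and each edge maps affinely to a cone, with integral derivative.
Let $w_v(e)$ be the derivative at $v$ along $e$.
The spine is \emph{transverse} (in degree $d$) if
\begin{enumerate}[(i)]
\item $h(\Gamma)$ misses $\Sing$;
\item $h^{-1}(\Wall)$ consists of $2$-valent vertices, called \emph{wall vertices};
\item the \emph{bend} $w_v\coloneqq\sum_{e\ni v}w_v(e)\in\Lambda_{h(v)}$ is tangent to the wall at each wall vertex, and is zero at the other vertices of valence $>1$.
\end{enumerate}
\end{defin}

For a wall vertex $v$, put $\nu_v=\nu_{h(v)}$ and $l_v=|\nu_v(w_v(e))|>0$.
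Both edges at $v$ give the same $l_v$.
Put
\[\delta_L=\sum_{\dim\sigma(v)=n-1}l_v\,[Y_{\sigma(v)}].\]
We denote the $1$-valent vertices by $v_1,\dots,v_m$, their cones by $\sigma_j$, and the outward derivatives by $u_j=-w_{v_j}(e)$.
Cylinders are the case $m=2$.

\section{Holomorphic curves and their formal moduli}\label{sec:formal}

Fix a transverse spine $L$ and a class $\beta$ of degree $\le d$.
Let $K=\C(\!(t)\!)$, $R=\C[\![t]\!]$ and $R_k=R/t^{k+1}$.
A subscript $k$ denotes reduction modulo $t^{k+1}$.
A finite extension of $K$ rescales $L$, so we assume that the edge lengths and the vertices of $L$ are integral.
Throughout, $\C$ may be replaced by any algebraically closed extension.

Let $\cX$ be the complement of $D$ in the generic fiber of the $t$-adic completion of $Y_R$.
It equals $X_K^\an$ when $Y$ is projective.
The valuations of local equations of the $D_i$ give a map $\trop\colon\cX\to\Sigma$.
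We make the following choices:
\begin{itemize}
\item a projective semistable model $\cP$ of $\bbP^1_K$ whose metrized dual graph is $\Gamma$;
\item a vertex $v_0$ which is not a wall vertex, and $p\in\cX(K)$ with $\trop(p)=h(v_0)$;
\item disjoint sections $z_0,\dots,z_m$ of $\cP$, with $z_j$ through a smooth point of the component $\cP_{v_j}$;
\item for $j\ge1$, local equations $x_{j,i}$ $(i\in\sigma_j)$ of the $D_i$ at the point $Y_{\sigma_j}$.
\end{itemize}
For $j\ge1$, let $\omega_j\colon\cP\to\bbP^1_R$ be a coordinate that sends $z_j$ to $0$ and contracts all components except $\cP_{v_j}$ to $\infty$.
Then $\Delta=\bigcap_j\{|\omega_j|\ge1\}$ is a compact analytic curve with skeleton $\Gamma$.

\begin{defin}[cf.\ \cite{KY,KWY}]\label{def:curve}
A \emph{holomorphic curve} over a finite $K$-algebra $A$ consists of a nodal rational curve $C$ over $A$, a map $C\to\bbP^1_A$ of degree one, and a morphism $f$ from the preimage of $\Delta$ to $\cX$.
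The components contracted in $\bbP^1$ are called \emph{bubbles}.
We require that
\begin{enumerate}[(i)]
\item no bubble lies over $z_0$ or over a disc $\{|\omega_j|\le1\}$, and each bubble contracted by $f$ has at least three nodes;
\item $\trop\circ f|_\Gamma=h$ and $f(z_0)=p$;
\item $f$ has class $\beta$, that is, the proper components of the special fiber of a formal model of $f$ have total class $\beta$;
\item (toric tails) $f$ maps the circle $\{|\omega_j|=1\}$ to the residue polydisc of $Y_{\sigma_j}$, and each $\omega_j^{-u_{j,i}}f^*x_{j,i}$ extends to an invertible function on $\{|\omega_j|\le1\}$.
\end{enumerate}
\end{defin}

We construct a formal model of their moduli space in three steps: the domains, the maps to $\cA$, and the lifts to $Y$.

\subsection*{The domains}

Let $\cP^\circ\subset\cP$ be the complement of the sections $z_j$, of the nodes, and of the components $\cP_v$ for which $v$ is not a wall vertex.
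Let $\fG$ be the $R$-stack of curves $C\to\cP$ obtained by attaching trees of bubbles at points of $\cP^\circ$, with the following decoration.
Each node $e$ on a bubble carries a class $\beta_e$, constant along the locus where $e$ persists.
We root the trees at $\cP$.
We require that the resulting classes $\beta_v$ of the bubbles are effective, stable, and of total degree $\le d$.
We put $u_e=D\cdot\beta_e$.

The stack $\fG$ is \'etale over the stack of Fulton-MacPherson degenerations of $\cP^\circ/R$.
It is of finite type and smooth of relative dimension zero over $R$, with affine stabilizers.
Consider a point of its special fiber, with set of bubble nodes $E$.
It has a smooth chart $U$ on which the smoothing parameters define a smooth map $(q_e)\colon U\to\bbA^E_R$.

\subsection*{The maps to $\cA$}

The $i$-th coordinate $h_i$ of $h$ defines an effective Cartier divisor $\sum_vh_i(v)\cP_v$ on $\cP$.
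We pull it back to the universal curve over $\fG$, and put
\[\cL_i=\cO\Big(\sum_vh_i(v)\cP_v-\sum_eu_{e,i}C_e\Big).\]
The degree of $\cL_i$ on a bubble $v$ is $D_i\cdot\beta_v$.
Let $s_i$ be the canonical rational section of $\cL_i$.
Consider a component $v$ of the curve at the center of the chart, lying over $\bar v\in\Gamma$.
Near its non-nodal points, $s_i$ is a generator of $\cL_i$ multiplied by
\[\chi_{v,i}=t^{h_i(\bar v)}\prod_{e\text{ between }v\text{ and }\bar v}q_e^{-u_{e,i}}.\]
Let $P\subset\Z\oplus\Z^E$ be the saturation of the monoid generated by the exponents of $t$, of the $q_e$ and of the $\chi_{v,i}$.
The scheme
\[U\times_{\bbA^1\times\bbA^E}\Spec\C[P]\]
is the normalization of $\Spec\cO_U[\chi_{v,i}]$.
These schemes glue to a normal stack $\fM$, affine and birational over $\fG$.

The $s_i$ are regular on the universal curve over $\fM$.
Indeed, at a bubble node $\xi\eta=q_e$ joining $v$ and $v'$, the section is a generator multiplied by $\chi_{v,i}\xi^c=\chi_{v',i}\eta^{-c}$ for some $c\in\Z$.
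So we obtain a map $C\to\cA$ over $\fM$.

The slice of the dual cone of $P$ on which $t$ has order $1$ is a polyhedron $\Pi\subset\R^E_{\ge0}$.
It consists of the lengths $(\ell_e)$ for which all positions
\begin{equation}\label{eq:positions}
h(\bar v)-\sum_{e\text{ between }v\text{ and }\bar v}\ell_eu_e
\end{equation}
lie in $\R^r_{\ge0}$.
Only finitely many polyhedra occur, and they scale with $L$.
We take $K$ so large that all their vertices are integral.

Put $\cL'_i=\cL_i(\sum_{j\ge1}u_{j,i}z_j)$.
Over $\fM_0$, the section $s_i$ vanishes near $z_j$ if $i\in\sigma_j$, and $u_{j,i}=0$ otherwise.
So over $\fM_0$ it is also a section of $\cL'_i$.

\begin{lem}\label{lem:finite}
Let $S\to\fG_0$ be a morphism, and let $s'_i$ be sections of $\cL'_i$ on $C_S$.
The locus in $S\times_\fG\fM$ where $s_i=s_i'$ for all $i$ is finite over $S$.
\end{lem}
\begin{proof}
The locus is a closed subscheme.
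\'Etale locally on $S$, evaluate along a section of $C_S$ through a general point of the component $v$.
This shows that on our locus, $\chi_{v,i}$ is the pullback of a function on $S$.
Finally, $\cO_\fM$ is finite over $\cO_\fG[\chi_{v,i}]$.
\end{proof}

\subsection*{The lifts to $Y$}

We work over $\fM_k$.
Let $\cU_j\subset C$ be the affine line with coordinate $\omega_j$, that is, the component $v_j$ without its node.
On $\cU_j$ the bundle $\cL_i$ is trivialized, and $s_i=t^{h_i(v_j)}$.
For $i\in\sigma_j$ this function is nilpotent.
So a lift to $Y$ factors through the formal neighborhood of $Y_{\sigma_j}$, on which the $x_{j,i}$ are coordinates.
The lift is thus given by arbitrary units $\xi_i$, with $x_{j,i}=t^{h_i(v_j)}\xi_i$.
In other words,
\[\cU_j\times_\cA Y\simeq\cU_j\times\Gm^n.\]
We define $\cY\to C$ by gluing $(C\setminus\bigcup_{j\ge1}z_j)\times_\cA Y$ to copies of $\cU_j\times\Gm^n$ with the new coordinates $\omega_j^{-u_{j,i}}\xi_i$.
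This map is smooth, separated and of finite type.

\begin{defin}
Let $M_k\to\fM_k$ be the space of sections $f$ of $\cY\to C$ with $f(z_0)=p$, whose geometric fibers have class $\beta_v$ on each bubble $v$ and total class $\beta$.
\end{defin}

This morphism is representable \cite{Ol2}.
Put $\cT=f^*T_{\cY/C}$.
As a space of sections of a smooth morphism, $M_k\to\fM_k$ has the perfect obstruction theory
\[\cE_k=\big(R\pi_*\cT(-z_0)\big)^\vee.\]
All this is compatible with reduction modulo powers of $t$.
For $k=0$, the space $\cY$ is the pullback of $Y\to\cA$ by the map $(\cL'_i,s_i)$.
So $M_0$ carries a map $f\colon C\to Y$, constant on the $\cU_j$, and $\cT=f^*T_Y(-\log D)$.

\begin{lem}\label{lem:M0}
The stack $M_0$ is finite over a locally closed substack of the stack of stable maps to $Y\times\cP_0$.
In particular, it is a separated Deligne-Mumford stack of finite type.
\end{lem}
\begin{proof}
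Consider the stable maps of class $\beta$ such that $C\to\cP_0$ lies in $\fG$, the point $f(z_0)$ is the reduction of $p$, and $f^*\cO(D_i)$ has the same multidegree as $\cL'_i$.
Since the genus is zero, there are unique isomorphisms $f^*\cO(D_i)\simeq\cL'_i$ extending those given by $p$ at $z_0$.
Now apply Lemma \ref{lem:finite}.
\end{proof}

\section{The special fiber}\label{sec:special}

\begin{thm}\label{thm:special}
The stack $M_0$ is proper.
The degree of the virtual pullback of $[\fM_0]$ to $M_0$ is the coefficient of $\sQ^\beta$ in
\[\sQ^{\delta_L}\prod_{v\text{ wall vertex}}[\sz^{-w_v}]\,f_{h(v)}^{\,l_v}.\]
\end{thm}

In a chart, the divisor $\fM_0$ is the sum of the toric divisors given by the vertices of $\Pi$.
Each has multiplicity one, because the vertices are integral.
Given a vertex of $\Pi$, contract the edges of length zero.
We obtain a decorated metric forest $\theta$ attached to $\Gamma$, which we call a \emph{rigid configuration}.

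Let $\fM_\theta$ be the reduced stack whose points are points of $\fM_0$ with a labeling of some nodes by the edges of $\theta$, lying on the corresponding toric divisor.
The map $\iota\colon\fM_\theta\to\fM_0$ is finite, of degree $|\Aut\theta|$ over its image.
Hence
\begin{equation}\label{eq:decomposition}
[\fM_0]=\sum_\theta\frac{\iota_*[\fM_\theta]}{|\Aut\theta|}.
\end{equation}
Put $M_\theta=M_0\times_{\fM_0}\fM_\theta$.

Let $J$ be the set of trees of $\theta$.
Let $J_v$ be the set of those attached at $v$, and $v(a)$ the vertex at which $a\in J$ is attached.
Cutting the curve over $\fM_\theta$ at the nodes $o_a$ labeled by the root edges, we obtain curves $C_a$ and a remaining curve $\Csp$.
Let $\fN_\theta\subset\fM_\theta$ be the open substack where all bubbles of $\Csp$ have class zero.

We call a forest $\theta$ \emph{admissible} if each $a\in J$, with the positions \eqref{eq:positions}, is a twig of some wall type $\tau_a$, and if, writing $u_a=u_{\tau_a}$,
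\begin{equation}\label{eq:admissible}
\sum_{a\in J_v}u_a=w_v\ \text{ for each wall vertex }v,\qquad\delta_L+\sum_{a\in J}\beta_{\tau_a}=\beta.
\end{equation}

\begin{lem}\label{lem:rigid}
Admissible forests are rigid.
Conversely, if $\theta$ is rigid and $M_\theta\ne\emptyset$, then $\theta$ is admissible and $M_\theta$ maps to $\fN_\theta$.
\end{lem}
\begin{proof}
The points in the relative interior of a face of $\Pi$ all have the same type.
A twig of a wall type is determined by its tip.
This gives the first claim.

Now take a point $f$ of $M_\theta$.
The subcurve attached to a vertex of $\theta$ maps to $D_i$ whenever the $i$-th coordinate of its position is positive.
So each $a\in J_v$ is a twig with tip $h(v)$, say of type $\tau_a$.
Its root edge lies in a cone containing $\sigma(v)$, hence in $B$.
Since $h(v)\notin\Sing$, the cone $h_{\tau_a}(\tau_{a,\out})$ has dimension $n-1$ and agrees with $\Wall$ near $h(v)$.
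In particular, the root edge lies in $\sigma(v)$, and the twig is in the relative interior of $\tau_{a,\out}$.
If $h_{\tau_a}$ had a kernel, $\theta$ would lie in the interior of a segment of $\Pi$.
So $\tau_a$ is a wall type.

The part of $\Csp$ over $v$ maps to $Y_{\sigma(v)}$, and its multidegree is $\sum_{e\ni v}w_v(e)-\sum_{a\in J_v}u_a\in\Z^r$.
This vector therefore vanishes in $\Lambda_{\sigma(v)}$, which is the first equation in \eqref{eq:admissible}.
If $\dim\sigma(v)=n$, this part is contracted.
Otherwise $u_{a,i_+}=0$ for $a\in J_v$, so its degree against $D_{i_+}$ is $l_v$, and its class is $l_v[Y_{\sigma(v)}]$.
On $\cP_v$, the section $s_{i_+}$ is nonzero and vanishes to order $l_v$ at a node of $\cP_0$.
So $\cP_v$ carries the whole class, and the bubbles have class zero.
The remaining claims follow.
\end{proof}

Fix an admissible $\theta$, and write $\fV_a=\fV_{\tau_a}$ and $\fW_a=\fW_{\tau_a}$.
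For each wall vertex $v$, choose a coordinate $\zeta$ on $\cP_v$ such that the nodes of $\cP_0$ are at $0$ and $\infty$, with $0$ on the side of $v_0$.
Let $F$ be the product over $v$ of the Fulton-MacPherson spaces of points in $\Gm\subset\cP_v$ labeled by $J_v$.
The positions of the points give a projective birational map $(\zeta_a)\colon F\to\Gm^J$.
Let $F^\circ\subset F$ be the locus without bubbles.
The curve $(\Csp,(o_a))$ defines a map $\fN_\theta\to F$.

\begin{lem}\label{lem:spine}
The map $(\cL'_i,s_i)\colon\Csp\to\cA$ over $\fN_\theta$ is pulled back from $F$.
After any base change, it has a unique lift to $Y$ with the value $p$ at $z_0$.
Over $F^\circ$, in the frames $t^{-h_i(v)}$, the lift on a wall component $\cP_v$ is
\[g_v(\zeta)=c_v\,\zeta^{w_v(e)}\prod_{b\in J_v}(1-\zeta/\zeta_b)^{-u_b}\ \in\ \Lambda_{\sigma(v)}\otimes\Gm.\]
Here $e$ is the edge towards $v_0$, and $c_v$ is a constant times a monomial in those $\zeta_b$ for which $v(b)$ lies strictly between $v_0$ and $v$.
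\end{lem}
\begin{proof}
The divisors $C_e$ belonging to $a\in J$ contribute $-u_{a,i}\,o_a$ to $\cL'_i|_{\Csp}$.
So the line bundles come from $F$.
Over a vertex $v$ we have $s_i=0$ for $i\in\sigma(v)$.
For $i\notin\sigma(v)$ we have $u_{a,i}=0$ for all $a\in J_v$, so $s_i$ comes from $\cP_0$.
This proves the first claim.

By Lemma \ref{lem:torsor}, the lifts on the part of $\Csp$ over $v$ are the sections of a torus torsor.
This torsor has degree zero on every component, by the balancing condition, by \eqref{eq:admissible}, and by the twists at the $z_j$.
So a value at one point extends to a unique section.
Starting at $z_0$, we propagate along the tree $\Gamma$.

The order of $g_v$ at a special point is the outgoing slope there.
This determines $g_v$ up to the factor $c_v$.
Passing from $0$ to $\infty$ on a wall component multiplies the leading coefficient by $\prod_b(-\zeta_b)^{u_b}$.
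Passing through a node of $\cP_0$, or through any other component, multiplies it by a constant.
\end{proof}

Since $\nu_v(u_b)=0$ for $b\in J_v$, we obtain functions
\begin{equation}\label{eq:psi}
\psi_a\coloneqq\nu_v(g_v)(\zeta_a)=\nu_v(c_v)\,\zeta_a^{\pm l_v}\qquad(a\in J_v).
\end{equation}
This system is triangular.
So $\psi=(\psi_a)\colon\Gm^J\to\Gm^J$ is finite of degree $\prod_al_{v(a)}$.

The restriction of $(\cL'_i,s_i)$ to $C_a$ is \eqref{eq:twigbundles} with $y_i=\chi_{v',i}$, where $v'$ is the component of $C_a$ containing $o_a$.
This substitution is a map of toric charts, and it sends the ray of $\theta$ to the relative interior of $\tau_a$.
In logarithmic terms, it splits the map at the node $o_a$.
Together with the lift at $o_a$ given by Lemma \ref{lem:spine}, it defines a morphism
\[\Phi\colon\fN_\theta\longrightarrow\prod_a\fW_a.\]

\begin{lem}\label{lem:proper}
There are open substacks $\fW'_a\subset\fW_a$, containing the images of the $M(\tau_a)$, such that $\Phi$ is projective over $\prod\fW'_a$.
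\end{lem}
\begin{proof}
Consider the closed substack of $F\times\prod\fV_a$ on which the two images of each $o_a$ in $Y$ agree.
On it the pieces glue to a curve in $\fG_0$ with a map to $\cA$.
The trivializations at $z_0$ identify the glued line bundles with the $\cL'_i$.
So $\fN_\theta$ is closed in the locus of Lemma \ref{lem:finite}, and is therefore finite over $F\times\prod\fV_a$.
As $\fW_a\to\fV_a$ is representable and separated, $\fN_\theta$ is finite over $F\times\prod\fW_a$.

Let $a\in J_v$ and $\nu=\nu_v$.
On $\fW_a$, the lift at $o_a$ trivializes the fiber of $\cL^\nu$ at $o_a$, by Lemma \ref{lem:torsor}.
The form $\nu$ vanishes on $u_a$ and on the positions of the top vertex.
So $y^\nu$ is a generically invertible rational section of the same line.
Let $\lambda_a$ be the ratio of the two, with the convention used for $g_v$.
Let $\fW'_a$ be the open substack on which $\lambda_a$ is invertible.

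A point of $M(\tau_a)$ has a type $\tau'$, which is a type of twigs having $\tau_a$ as a face.
The root edge of $\tau'$ lies in a cone containing $\sigma(v)$.
By Lemma \ref{lem:dim}, the cones $h_{\tau'}(\tau'_\out)\supset h_{\tau_a}(\tau_{a,\out})$ have the same span.
So the exponent of $y^\nu$ vanishes on $\tau'$, and $y^\nu$ is a unit at this point.
Thus $M(\tau_a)$ maps to $\fW'_a$.

On $\fN_\theta$, the section $y^\nu$ pulls back to the canonical rational section of $\cL^\nu$.
This is the frame used for $\nu(g_v)$, because $\nu(h(v))=0$.
Hence $\Phi^*\lambda_a=\psi_a$.
So $\Phi^{-1}(\prod\fW'_a)$ is finite over the fiber product $F\times_{\psi,\,\Gm^J,\,\lambda}\prod\fW'_a$, which is projective over $\prod\fW'_a$.
\end{proof}

\begin{lem}\label{lem:degree}
The map $\Phi$ has degree $\prod_a l_{v(a)}k_{\tau_a}$ over every generic point of $\prod\fW_a$, and its source and target have the same pure dimension.
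\end{lem}
\begin{proof}
We compute on the dense open toric strata $\fN_\theta^\circ$ and $\fW_a^\circ$.
Let $Z_a$ be the stack of labeled curves whose dual graph is exactly that of $\tau_a$, equipped with a nonzero tangent vector at $o_a$ and, at each node, a nonzero element of the tensor product of the two tangent lines.

The toric coordinates on $\fN^\circ_\theta$ are the units $\bar q_e=q_e/t^{\ell_e}$, for the edges $e$ of $\theta$.
They are precisely such elements.
For a root edge, we trivialize the tangent line of $\cP_v$ by $\zeta\partial_\zeta$.
Hence
\[\fN_\theta^\circ=F^\circ\times\prod Z_a.\]

The stratum $\fW^\circ_a$ is obtained from invertible coordinates $(y_i,\bar q_e)$ by dividing by $\Gm^r$ and by the torus of the cone $\tau_a$, and then adding a lift at $o_a$.
We use $\Gm^r$ to set $y=1$.
A tangent vector at $o_a$ trivializes the bundles \eqref{eq:twigbundles} at $o_a$.
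So the lift becomes a point of $T_a\coloneqq\Lambda_{\sigma(v(a))}\otimes\Gm$.
The torus of $\tau_a$ now acts on $T_a$ through the position of the top vertex, and rescaling the tangent vector acts through $u_a$.
Hence
\[\fW_a^\circ=[(Z_a\times T_a)/S_a],\]
where $S_a$ is the torus of the cone $\tau_{a,\out}$, acting on $T_a$ through $h_{\tau_a}$.

Write the node $o_a$ as $\xi\eta=q_e$, with $\xi=\zeta/\zeta_a-1$ on $\cP_v$.
Near it, $\cL_i$ is generated by
\[t^{-h_i(v)}\xi^{u_{a,i}}=t^{-h_i(v)+\ell_eu_{a,i}}\,(\eta/\bar q_e)^{-u_{a,i}}.\]
The right side is the trivialization used in the previous paragraph.
The left side depends only on $\Csp$.
So $\Phi$ is induced by the identity of $\prod Z_a$ and by the maps $\gamma_a\colon F^\circ\to T_a$, where $\gamma_a$ is the leading coefficient of $g_v$ at $\zeta_a$ with respect to $\xi$.

After base change to $\prod(Z_a\times T_a)$, the map $\Phi$ becomes the product of the identity of $\prod Z_a$ with
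\[F^\circ\times\prod S_a\longrightarrow\prod T_a,\qquad(\zeta,(s_a))\longmapsto\big(h_{\tau_a}(s_a)\,\gamma_a(\zeta)\big)_a.\]
The map $h_{\tau_a}\colon S_a\to\ker\nu_{v(a)}$ is an isogeny of degree $k_{\tau_a}$.
The induced map $F^\circ\to\prod T_a/\ker\nu_{v(a)}=\Gm^J$ is $\psi$.
The lemma now follows from \eqref{eq:psi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:special}]
Let $\theta$ be admissible.
By Lemmas \ref{lem:rigid} and \ref{lem:spine}, a point of $M_\theta$ consists of a point of $\fN_\theta$ and lifts of the $C_a$ to $Y$ with prescribed values at the $o_a$.
So
\[M_\theta=\fN_\theta\times_{\prod\fW_a}\prod M(\tau_a).\]
By Lemma \ref{lem:proper}, $M_\theta$ is proper.
The finitely many $M_\theta$ cover $M_0$, so $M_0$ is proper by Lemma \ref{lem:M0}.

The bundle $\cT$ is trivial on the fibers of $\Csp$, by Lemma \ref{lem:torsor}.
Hence $R\pi_*(\cT(-z_0)|_{\Csp})=0$.
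The exact sequence
\[0\to\bigoplus_a\cT|_{C_a}(-o_a)\to\cT(-z_0)\to\cT(-z_0)|_{\Csp}\to0\]
then identifies the obstruction theory of $M_\theta\to\fN_\theta$ with the pullback of that of $\prod M(\tau_a)\to\prod\fW_a$.
By Lemmas \ref{lem:proper} and \ref{lem:degree}, the virtual pullback of $[\fM_\theta]$ has degree
\[\prod_al_{v(a)}\,k_{\tau_a}\deg[M(\tau_a)]^\vir.\]

An admissible $\theta$ is specified by the numbers $n_{v,\tau}$ of twigs of type $\tau$ at $v$, for the wall types with $h(v)\in h_\tau(\tau_\out)$, subject to \eqref{eq:admissible}.
We have $|\Aut\theta|=\prod n_{v,\tau}!\,|\Aut\tau|^{n_{v,\tau}}$.
By \eqref{eq:decomposition}, the total degree is
\[\sum_{(n_{v,\tau})}\ \prod_{v,\tau}\frac{(l_vk_\tau W_\tau)^{n_{v,\tau}}}{n_{v,\tau}!}.\]
This is the stated coefficient.
\end{proof}

\section{The wall-crossing formula}\label{sec:formula}

\begin{prop}\label{prop:algebraize}
There is a proper Deligne-Mumford stack $M$ over $R$, with a map $M\to\fM$ and a relative perfect obstruction theory $\cE$, which reduce to $M_k\to\fM_k$ and $\cE_k$ for all $k$.
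\end{prop}
\begin{proof}
Embed $Y$ in a projective space $\bbP^s$ whose coordinate $S_0$ does not vanish at the points $Y_{\sigma_j}$.
Over $M_k$, the section $f$ gives a map $C\setminus\bigcup_{j\ge1}z_j\to Y$.
Extend $f^*\cO(1)$ across the $z_j$ by means of the generator $f^*S_0$.
The function $f^*(S_\alpha/S_0)$ has at $z_j$ a polar part $\Theta_{\alpha,j}$, which is a polynomial in $\omega_j^{-1}$ with coefficients divisible by $t$.
Since $\omega_j^{-1}$ is regular on $C\setminus z_j$, the sections
\[f^*S_\alpha-\sum_j\Theta_{\alpha,j}\,f^*S_0\]
are regular on $C$.
They define a map $C\to\bbP^s$ which agrees with $f$ modulo $t$.
We thus obtain compatible morphisms from the $M_k$ to the proper $R$-stack of stable maps to $\bbP^s\times\cP$ of the relevant degree.
They are finite, by Lemma \ref{lem:M0} and the properness of $M_0$.
Grothendieck's existence theorem \cite{Ol1} now gives $M$.
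The stack $\fM$ is noetherian with affine stabilizers.
So by Tannaka duality \cite[Theorem 1.1]{HR} and the existence theorem, the maps $M_k\to\fM$ come from a map $M\to\fM$.

The bundle $\cT$ also algebraizes.
Put $\cE=(R\pi_*\cT(-z_0))^\vee$.
Let $\bbL$ and $\bbL_k$ be the cotangent complexes of $M/\fM$ and $M_k/\fM_k$, truncated to degrees $\ge-1$.
Locally, $M$ is defined by an ideal $\cI$ in a smooth space over $\fM$.
The terms in degree $-1$ are then $\cI/\cI^2$ and $\cI/(\cI^2+\cI\cap(t^{k+1}))$.
By the Artin-Rees lemma, the maps $\bbL\otimes^{\mathbf L}_RR_k\to\bbL_k$ induce isomorphisms on the pro-systems of cohomology sheaves.
Since $M$ is proper, $\mathrm{RHom}(\cE,\bbL)$ has finitely generated cohomology.
Therefore
\[\Hom(\cE,\bbL)=\varprojlim\Hom(\cE,\bbL\otimes_R^{\mathbf L}R_k)=\varprojlim\Hom(\cE_k,\bbL_k),\]
and the obstruction theories come from a map $\cE\to\bbL$.
By the same isomorphism of pro-systems, the cohomology sheaves of its cone in degrees $-1$ and $0$ vanish modulo $t$.
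As $M$ is proper, they vanish by Nakayama's lemma.
\end{proof}

If $M\ne\emptyset$, then $D\cdot\beta=\sum_ju_j$ involves only essential indices.
So $\cE$ has rank $-(K_Y+D)\cdot\beta=0$, and the virtual pullback $[M_K]^\vir$ of $[\fM_K]$ is a zero-cycle.
Let $M_K^\circ\subset M_K$ be the open substack on which the $s_i$ have no zeros on the curve.

\begin{prop}\label{prop:modular}
For every finite $K$-algebra $A$, the groupoid $M_K^\circ(A)$ is the groupoid of holomorphic curves over $A$.
\end{prop}
\begin{proof}
We may assume that $A$ is local, with residue field $K'$ and valuation ring $R'\subset K'$.
By descent we may enlarge $K'$.
The preimage of $R'$ in $A$ is a filtered union of finite $R$-algebras $A_\alpha$.
By properness, a point of $M^\circ_K(A)$ extends over some $A_\alpha$.
The generic fiber of the resulting formal section $f$ is a holomorphic curve.
Indeed, $f^*D_i$ is the divisor of $s_i$, and the tail condition is built into $\cY$.

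Conversely, take a holomorphic curve, and suppose first that $A=K'$.
By semistable reduction, $C$ has a unique model over $R'$ which maps to $\cP$, on which $f$ extends away from the $z_j$, and which is stable for these two maps.
The multiplicities of the $f^*D_i$ define a map from its dual graph to $\Sigma$, extending $h$.
At a proper component $v$, the outgoing slopes sum to $D\cdot\beta_v$.
A node that persists in the generic fiber has slope zero, and we give it length one.

So each tree hanging off $\Gamma$ is a twig of degree $\le d$, and its root edge lies in $B$.
Its tip lies in $\Wall$, so it is attached at a wall vertex.
A component over a node of $\cP$ would therefore be $2$-valent and map to a zero-dimensional stratum, contrary to stability.
Thus the model is an $R'$-point of $\fG$.
The valuation of $\chi_{v,i}$ is the multiplicity of $f^*D_i$ along $v$, which is nonnegative.
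So the point lifts to $\fM$, and $f^*D_i$ is the divisor of $s_i$.
By the tail condition, $f$ is a section of $\cY$ modulo every power of $t$.
This gives a point of $M(R')$.

For general $A$, we apply this to the reduction modulo nilpotents, and work in finitely many affine charts.
A function over $A$ whose reduction is integral is defined over $A_\alpha$ for large $\alpha$.
We apply this remark first to the coordinates on a chart of $\fG$ and to the generators of $P$, which yields a point of $\fM(A_\alpha)$.
We then apply it to the coordinates of $f$, and to the units that compare $f^*D_i$ with $s_i$ or express the tail condition, together with their inverses.
This yields a point of $M(A_\alpha)$.
Isomorphisms extend in the same way.
The two constructions are inverse to each other, by uniqueness of the stable model and flatness over $R$.
\end{proof}

Thus $M_K$ is a compactification of the space of holomorphic curves.
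The added points have bubbles meeting $D$.

\begin{defin}
The \emph{number of holomorphic curves} with spine $L$ and class $\beta$ is $N(L,\beta)=\deg[M_K]^\vir$.
\end{defin}

\begin{prop}\label{prop:naive}
Suppose that $(Y,D)$ is semipositive, or is a Looijenga pair.
Then $M_K=M_K^\circ$.
If moreover $X$ contains no complete rational curve, then $M_K$ is a finite $K$-scheme of length $N(L,\beta)$.
\end{prop}
\begin{proof}
A point of $M_K$ lies in the toric stratum of a face on which $t$ has order zero.
An interior point of this face gives lengths $\ell_e>0$ to the nodes of the curve, such that all positions $-\sum\ell_eu_e$ of the bubbles lie in $\R^r_{\ge0}$.
We must show that these positions vanish.
In the semipositive case, $\sum_i\kappa_iu_{e,i}\ge0$ for all $e$, which suffices.
For a Looijenga pair, each bubble tree gives a twig with tip at the origin, and we apply Lemma \ref{lem:radial}.

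Under the second assumption there are no bubbles, and hence no automorphisms.
Every $f$ maps the residue disc of $z_0$ to a fixed polydisc.
Evaluation at a point of this disc is therefore constant on each connected reduced component of the proper space $M_K^\an$.
By analytic continuation, $f$ is constant on each such component, so $M_K$ is finite.
Its dimension equals its virtual dimension, so $[M_K]^\vir=[M_K]$.
\end{proof}

\begin{thm}[Wall-crossing formula]\label{thm:main}
Let $(Y,D)$ be a log Calabi-Yau pair, and let $L$ be a spine which is transverse in degree $d$.
Then, modulo classes of degree $>d$,
\[\sum_\beta N(L,\beta)\,\sQ^\beta=\sQ^{\delta_L}\prod_{v\text{ wall vertex}}[\sz^{-w_v}]\,f_{h(v)}^{\,l_v}.\]
\end{thm}
\begin{proof}
The stack $\fM$ is flat over $R$, and virtual pullback commutes with intersection with the divisor $t=0$.
So by Proposition \ref{prop:algebraize}, the class $[M_K]^\vir$ specializes to the virtual pullback of $[\fM_0]$.
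Specialization preserves the degree, because $M$ is proper.
We conclude by Theorem \ref{thm:special}.
\end{proof}

\section{The symmetry property and other consequences}\label{sec:consequences}

We first check that our numbers extend those of \cite{Y1}.

\begin{prop}\label{prop:yu}
Let $(Y,D)$ be a Looijenga pair, and let $L$ be an extendable spine in the sense of \cite{Y1}.
Let $\widehat\beta$ be the sum of $\beta$ and the class of the extension.
If $L$ is transverse in the degree of $\widehat\beta$, then $N(L,\beta)$ is the number of holomorphic cylinders defined in \cite[\S5]{Y1}.
\end{prop}
\begin{proof}
Let $L'$ be the extended spine, cut off beyond all its intersections with $\Wall$.
By Lemma \ref{lem:radial}, a wall vertex without bend contributes the factor $1$ in Theorem \ref{thm:main}.
The class of the extension is $\delta_{L'}-\delta_L$.
So $N(L,\beta)=N(L',\widehat\beta)$.

Yu's number is the virtual degree of a proper stack of graphs of stable maps, see \cite[\S5]{Y1} and \cite[\S2]{Y2}.
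These maps have class $\widehat\beta$ and the given extended spine, meet $D$ only at $z_1$ and $z_2$, and send $z_0$ to $p$.
The outward derivatives of $L'$ lie in the cones $\sigma_j$.
So a toric tail stays in the residue polydisc, and extends $f$ to such a stable map.
Conversely, by the proof of Proposition \ref{prop:modular}, such a stable map has no twigs over the tails, and hence satisfies the tail condition.
By Propositions \ref{prop:modular} and \ref{prop:naive}, we obtain a morphism between the two proper stacks which is an equivalence over all finite $K$-algebras.
It is therefore an isomorphism.

Relative to the stack of curves, both virtual tangent complexes have the class of $R\pi_*(f^*T_Y(-\log D)(-z_0))$, because the graph coordinate contributes $R\pi_*\cO(-z_0)=0$.
The virtual class depends only on this K-theory class and on the stack \cite{Si}.
\end{proof}

The three statements below are read off from Theorem \ref{thm:main}.
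They hold for all log Calabi-Yau pairs and all transverse spines.

\begin{cor}\label{cor:symmetry}
\begin{enumerate}[(i)]
\item \textup{(Symmetry)} The number $N(L,\beta)$ is independent of the vertex $v_0$ carrying the point constraint. It is also independent of $p$, of the marked domain, and of the coordinates defining the tails.
\item \textup{(Gluing)} If $L$ is cut into $L_1$ and $L_2$ at a rational interior point of an edge, then $N(L,\beta)=\sum_{\beta_1+\beta_2=\beta}N(L_1,\beta_1)N(L_2,\beta_2)$.
\item \textup{(Broken lines)} Let $L$ be the path of a broken line for the canonical wall structure, truncated before it meets $\Wall$. Then $\sum_\beta N(L,\beta)\sQ^\beta$ is the sum of the final coefficients of all broken lines with this path.
\end{enumerate}
\end{cor}

Part (iii) is \cite[Conjecture 1.3]{Y2}, extended to all dimensions.
The sum accounts for the different ways of distributing $\beta$ among the bends.

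Next we compare with \cite{KWY}.
When there are no complete rational curves, the counts of loc.\ cit.\ are the lengths of the spaces in Definition \ref{def:curve}, for $p$ lying over a point of the essential skeleton.
Such a point $p$ is available after extending the residue field.
Let $x\in\Wall\setminus\Sing$ be a rational point, and let $w\in\Lambda_x$ be tangent to the wall.
Let $L_{x,w}$ be a short spine with a single wall vertex, mapping to $x$, with multiplicity $1$ and bend $w$.
The non-archimedean wall function at $x$ is the generating series of the counts for these spines, see \cite{KWY,HY}.
In our conventions it is
\[f_x^\an=\sum_{w,\beta}N(L_{x,w},\,\delta_{L_{x,w}}+\beta)\,\sQ^\beta\sz^{-w}.\]

\begin{cor}\label{cor:scattering}
For every log Calabi-Yau pair we have $f_x^\an=f_x$.
Suppose that $(Y,D)$ is semipositive and that $X$ contains no complete rational curve.
Then all coefficients of $f_x$ are nonnegative integers.
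If $X$ is affine, the scattering diagram of \cite{KWY} is thus the canonical wall structure of \cite{GS}.
\end{cor}
\begin{proof}
Combine Theorem \ref{thm:main} with Proposition \ref{prop:naive}.
\end{proof}

\begin{cor}
If $(Y,D)$ is semipositive and $X$ is affine, then the mirror algebras of \cite{KWY} and \cite{GS2} have the same structure constants.
\end{cor}
\begin{proof}
In both algebras the theta function of $0$ is the unit.
So let $m_0,m_1,m_2$ be integral points of $B$ with $m_1,m_2\ne0$.
The structure constant of \cite[\S1]{KWY} counts discs of class $\beta$ which meet $D$ only at two marked points, with contact orders $m_1$ and $m_2$, and which have a toric tail of slope $-m_0$.
A point of the boundary circle is constrained to $p$, where $\trop(p)$ is general and close to the ray of $m_0$.
We may choose the domain so that the branch point $b$ of its skeleton is very close to the boundary.

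Follow a leg of the spine of such a disc, starting from $b$.
As in Proposition \ref{prop:modular}, it bends only where twigs are attached.
Its slopes lie in a finite set, and each bend or crossing of a codimension one cone uses a nonzero part of $\beta$.
Until it meets $\Sing$, it crosses $\Wall$ transversally.
So moving $h(b)$ moves each of its segments through an open set of parallel lines.
Hence for general $h(b)$ no leg meets $\Sing$.

We truncate the legs as in Proposition \ref{prop:yu}.
The structure constant becomes the sum of the $N(L,\beta)$ over finitely many transverse spines.
By Theorem \ref{thm:main}, this is the weighted number of pairs of broken lines ending at $h(b)$, with asymptotic directions $m_1$ and $m_2$, total class $\beta$, and final exponents summing to $m_0$.
This is the structure constant of the ring of theta functions \cite{GHS}, which equals that of \cite{GS2} by \cite[Theorem C]{GS}.
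\end{proof}

Semipositivity restricts only the choice of compactification.

\begin{lem}\label{lem:mmp}
Let $(Y,D)$ be a log Calabi-Yau pair with $X$ affine.
Suppose that $K_Y+D\sim_\Q\sum\mu_iD_i$ has Kodaira dimension zero.
Then $X$ is the interior of a semipositive log Calabi-Yau pair.
\end{lem}
\begin{proof}
Embed $X$ as a closed subvariety of an affine space.
Let $(Y_1,D^1)$ be an snc compactification dominating both $Y$ and the projective closure.
The pullback $H$ of the hyperplane at infinity is big and base point free, with support $D^1$.
Let $G\in|H|$ be general.
For $0\le\epsilon\le1/2$, the dlt boundary $D^1+\epsilon G$ is $\Q$-linearly equivalent to the big klt boundary $D^1-\epsilon'H+(\epsilon+\epsilon')G$, where $\epsilon'>0$ is small.

By \cite{BCHM}, a minimal model program for it terminates, and only finitely many models occur as $\epsilon$ varies.
Let $(Y_2,D^2)$ be a model occurring for a sequence $\epsilon\to0^+$.
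It is $\Q$-factorial and dlt, and it is a weak log canonical model for $\epsilon=0$.
So $K_{Y_2}+D^2$ is semiample of Kodaira dimension zero, hence torsion.
It follows that the image of $H$ is nef.

The divisor $K_{Y_1}+D^1+\epsilon G$ is equivalent to an effective divisor supported on $D^1$.
So the program does not change $X$.
As $X$ is affine, its complement in $Y_2$ is a connected divisor, namely $D^2$.
The monomial valuations in a maximal cone of $B$ have log discrepancy zero for $(Y_2,D^2)$, so $D^2$ has a zero-dimensional stratum.
By \cite[\S1.2]{GS}, a resolution which is an isomorphism over the snc locus, followed by blowups of strata, is a log Calabi-Yau pair.
The pullback of the image of $H$ shows that this pair is semipositive.
\end{proof}

\section{The example of a blown-up surface}\label{sec:example}

Let $(Y,D)$ be any Looijenga pair, for instance one with negative definite boundary.
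Let $E_1,\dots,E_s$ be disjoint $(-1)$-curves, not contained in $D$, which meet $D_1$.
Let $n_1,\dots,n_s\ge0$.
Let $L$ be a short spine which crosses the ray of $D_1$ with multiplicity $l$, and whose bend is $n_1+\dots+n_s$ times the primitive vector $u$ of this ray.
The spine need not be extendable.

\begin{prop}
We have
\[N\Big(L,\ l[D_1]+\sum_jn_j[E_j]\Big)=\prod_j\binom{l}{n_j}.\]
\end{prop}
\begin{proof}
In dimension two, a wall type has a single vertex besides the tip, and this vertex maps to the origin.
Consider a connected curve whose class is an effective summand of $\sum n_j[E_j]$.
It is contracted by the blowdown of the $E_j$, so its class is $k[E_j]$ for some $j$ and $k$.
For this type we have $k_\tau=k$, and $W_\tau=(-1)^{k-1}/k^2$ by the multiple cover formula \cite[Proposition 5.2]{GPS}.
So the relevant factor of the wall function is $\prod_j(1+\sQ^{E_j}\sz^{-u})$.
We conclude by Theorem \ref{thm:main}.
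\end{proof}

\begin{rem}
For the del Pezzo surface of degree $7$ and $s=1$, these are the binomial coefficients found in \cite[\S7]{Y1}.
\end{rem}

\end{document}
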